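\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\hG}{\widehat G}
\newcommand{\hT}{\widehat T}
\newcommand{\fr}{\mathfrak}
\newcommand{\eps}{\varepsilon}

\title[Exhaustion in density one]{Exhaustion in density one and an asymptotic local Langlands correspondence in every residue characteristic}
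\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be an absolutely almost simple group over a finite extension $F$ of $\Q_p$, with Coxeter number $h$. If $G$ is tame and $p$ is prime to the order of its Weyl group, then towers of twisted Levi subgroups produce all supercuspidal representations of $G(F)$ and all cuspidal enhanced Langlands parameters.

We prove exhaustion on both sides, up to a set of density zero, with no condition on $p$ or on the ramification of $G$. Outside this set we obtain a bijection between discrete series and enhanced parameters which satisfies the formal degree formula of Hiraga, Ichino and Ikeda. In particular, the supercuspidal representations and the cuspidal enhanced parameters of degree at most $B$ are counted by the same explicit main term, of order $B^{2/h}$, with a power saving. We also determine the proportion of parameters whose wild inertia image lies in a torus.
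\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that a reductive group $G$ over a $p$-adic field $F$ splits over a tame extension, and that $p$ is prime to the order of its Weyl group $W$. Fintzen \cite{Fin} showed that Yu's construction \cite{Yu} then gives every supercuspidal representation of $G(F)$. Mishra \cite{Mis} has proved the parallel statement for cuspidal enhanced Langlands parameters. The purpose of such exhaustion theorems is to compare the two sides of the local Langlands correspondence. When $p$ divides $|W|$, both descriptions can fail. For groups such as $F_4$ or $E_8$ over $\Q_2$, we know of no result in the literature showing even that the two sides have the same size.

We prove that they do, in an asymptotic sense, for all $p$ and all absolutely almost simple groups. Inner forms and wildly ramified groups are allowed. We order both sides by formal degree, because depth is not always preserved at small primes.

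\subsection{The statement}

From now on $F$ is a finite extension of $\Q_p$ and $G$ is absolutely almost simple over $F$. Let $R$ be its absolute root system, $\ell$ its rank and $h$ its Coxeter number, so that $|R|=\ell h$.

Write $\Pi(G)$ for the set of discrete series representations of $G(F)$, and $d(\pi)$ for the formal degree. Write $\Phi(G)$ for the set of relevant discrete enhanced parameters $(\phi,\rho)$, and put
\begin{equation}\label{eq:HII}
 d(\phi,\rho)=\frac{\dim\rho}{|S_\phi|}\,\bigl|\gamma(0,\Ad\circ\phi,\psi)\bigr|,
 \qquad S_\phi=Z_{\hG}(\phi).
\end{equation}
We call both numbers the \emph{degree}. Section~\ref{sec:conv} fixes the normalizations. Conjecturally there is a bijection $\Pi(G)\to\Phi(G)$ which preserves degrees \cite{HII} and matches supercuspidal representations with cuspidal enhanced parameters \cite{AMS}.

Let $S$ be an elliptic maximal torus of $G$, and let $W_S$ be the group of $F$-points of $N_G(S)/S$. For $X$ in the dual $\fr s^*$ of its Lie algebra, put $D(X)=\prod_{\alpha\in R}X(d\alpha^\vee(1))$. With $\Gamma=\Gal(\overline F/F)$, define
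\begin{equation}\label{eq:V}
\begin{gathered}
 m_S=\frac{|H^1(F,S)|\,\vol S(F)}{|Z(\hG)^\Gamma|\,|W_S|},\\
 V_S(B)=m_S\vol\bigl\{X\in\fr s^*:|D(X)|^{1/2}\le B\vol S(F)\bigr\}.
\end{gathered}
\end{equation}
Let $V(B)$ be the sum of the $V_S(B)$ over the stable classes of elliptic maximal tori, tame or wild. Finally put
\[
 \beta=\max_{R'}\frac{\ell-\operatorname{rank}R'}{|R|-|R'|},
\]
where $R'$ runs over the nonempty proper Levi subsystems of $R$. If $\ell=1$, put $\beta=0$. Each component of $R'$ has Coxeter number less than $h$, so $|R'|<h\operatorname{rank}R'$. Hence $\beta<1/h$.

\begin{maintheorem}\label{thm:main}
For every $p$ there are subsets $\Pi_{\mathrm{reg}}\subset\Pi(G)$ and $\Phi_{\mathrm{reg}}\subset\Phi(G)$ with the following properties, for all $\eps>0$ and $B\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item The members of $\Pi_{\mathrm{reg}}$ are supercuspidal and compactly induced, and those of $\Phi_{\mathrm{reg}}$ are cuspidal. There is a bijection
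\[
 \Pi_{\mathrm{reg}}\xrightarrow{\ \sim\ }\Phi_{\mathrm{reg}},\qquad \pi\longmapsto(\phi,\rho),
 \qquad\text{with}\quad d(\pi)=d(\phi,\rho).
\]
\item Each of the sets $\Pi(G)\setminus\Pi_{\mathrm{reg}}$ and $\Phi(G)\setminus\Phi_{\mathrm{reg}}$ has $O(B^{2\beta+\eps})$ elements of degree at most $B$.
\item We have $V(B)\asymp B^{2/h}$. The number of supercuspidal representations of degree at most $B$, and the number of relevant cuspidal enhanced parameters of degree at most $B$, are both
\[
 V(B)+O(B^{2\beta+\eps}).
\]
The same holds for $\Pi(G)$ and $\Phi(G)$.
\end{enumerate}
\end{maintheorem}

Both sets in (i) are divided into pieces of bounded size, indexed by the \emph{cells} of Definition~\ref{def:cell}. A cell records an elliptic torus and the restriction of one of its characters to a fixed small open subgroup. The bijection preserves cells.

The theorem also measures how much the tame constructions miss. A parameter is \emph{torally wild} if it maps wild inertia into a torus of $\hG$. Every parameter built from a tame tower as in \cite{Mis} has this property.

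\begin{maincorollary}\label{cor:density}
Give each relevant cuspidal enhanced parameter of degree $d\le B$ the weight $d^{-2/h}$. As $B\to\infty$, the weighted proportion of torally wild parameters has a limit. It is positive if and only if some elliptic maximal torus of $G$ is tame, and it equals $1$ if and only if all of them are. For $G=\SL_2$ and $p=2$ it equals
\[
 \frac{(q+1)^2}{(q+1)^2+8q},
\]
where $q$ is the order of the residue field. Over $\Q_2$ this is $9/25$.
\end{maincorollary}

Theorem~\ref{thm:main} falls short of the full correspondence. We do not match the exceptional sets in (ii), and on the Galois side the exceptional set contains every discrete parameter which is nontrivial on $\SL_2$. We do not single out a canonical bijection inside a cell, or prove character identities. The proof uses characteristic zero throughout.

\subsection{The two exhaustion arguments}

Part (ii) is the main point. Its proof does not classify the exceptional objects. On each side we attach to every object a point $X$ of a Cartan subspace, up to bounded error. We then show that only boundedly many objects lie over a given $X$, and that their degrees are at least a constant times $\prod_\alpha\max(1,|X(d\alpha^\vee(1))|)^{1/2}$. The exceptional objects lie over points near a root hyperplane, and there are few such points.

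On the Galois side we follow the reduction in \cite{DF,Mis}, with wild inertia replaced by one fixed deep ramification subgroup. Jordan's theorem makes the image of that subgroup toral for all discrete parameters at once. Central twisting then sorts the parameters into finitely many families.

On the representation side we restrict to one fixed pro-$p$ subgroup $K$. A compactness argument moves some $K$-type close to a Cartan subspace. The lower bound for $d(\pi)$ comes from divisibility: $d(\pi)$ is a nonzero rational combination of dimensions of $K$-types, with bounded denominators, and these dimensions are powers of $p$.

\subsection{Relation to earlier work}

For tame groups, Kaletha \cite{Kal19,Kal21} attached packets to torally wild supercuspidal parameters, and Schwein \cite{Sch} and Ohara \cite{Oha} verified the formal degree formula for them. Correspondences for tame groups are also given in \cite{MisLLC,Tame}, and Cotner--Feng \cite{CF} compare Yu's representations with their Fargues--Scholze parameters. These works concern tame data. Fam \cite{Fam} constructs further supercuspidal representations at small primes.

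For $\mathrm{GL}_n$, Henniart \cite{Hen} proved an exact numerical correspondence for all $p$. For quasi-split classical groups and for $G_2$ the correspondence itself is known \cite{Art,GS}. Our argument is local and uses none of these results.

The exponent $2/h$ was found by Larsen--Lubotzky \cite{LL} as the abscissa of convergence of the representation zeta function of the compact group $\SL_1(D)$. Lemma~\ref{lem:wall} is an estimate of the kind used there. For $\SL_1(D)$, part (iii) refines their result to an asymptotic formula. Asymptotics for Yu's representations of growing formal degree are studied in \cite{KST}.

Several ideas in the proof are classical. Moving $K$-types by conjugation is the method of Howe and Harish-Chandra \cite{How74,HC}. The construction in Section~\ref{sec:regular} is the Heisenberg--Weil construction of Howe and Yu, applied to characters so deep that tameness is not needed.

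\section{Conventions and two volume computations}\label{sec:conv}

Let $\OO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. Extend the absolute value with $|\varpi|=q^{-1}$ to $\overline F$. The character $\psi$ of $F$ is trivial on $\OO$ and nontrivial on $\varpi^{-1}\OO$, and $\vol\OO=1$. The Weil, inertia and wild inertia groups are $W_F$, $I_F$ and $P_F$, and $I_F^r$ is the upper ramification filtration. Lie algebras of $F$-groups are identified with their $F$-points. Implied constants depend only on $G$, $F$, $\eps$ and the auxiliary choices.

A Chevalley basis over $\overline F$ defines an invariant top form $\omega_G$, unique up to sign. We use the Haar measure $|\omega_G|$ on $G(F)$ and on $\fr g$, as in \cite{GG} and the correction to \cite{HII}. We do the same for tori. Dual spaces carry the measures dual with respect to $\psi$.

We use the finite form ${}^LG=\hG\rtimes\Delta$, where $\Delta$ is the image of $\Gamma$ in the group of pinned automorphisms. Let $\hT$ be the pinned maximal torus. A parameter $\phi:W_F\times\SL_2(\C)\to{}^LG$ is discrete if $S_\phi$ is finite. Then $\phi(W_F)$ is finite, since a power of the image of Frobenius lies in $S_\phi$. The gamma factor in \eqref{eq:HII} is finite and nonzero.

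Let $S_\phi^+$ and $Z^+$ be the inverse images of $S_\phi$ and $Z(\hG)^\Gamma$ in $\hG_{\mathrm{sc}}$. Realizing $G$ as a rigid inner twist gives a character $\zeta$ of $Z^+$ \cite{Kal16}. A relevant enhancement is an irreducible representation $\rho$ of $S_\phi^+$ on which $Z^+$ acts by $\zeta$. Enhanced parameters are taken up to $\hG$-conjugacy. We need two facts about cuspidality: cuspidal enhanced parameters are discrete, and every enhancement of a discrete parameter trivial on $\SL_2$ is cuspidal.

\subsection{Tori and cells}

There are finitely many $G(F)$-classes of maximal tori. Fix a set $\mathscr S$ of representatives. The stable classes of elliptic maximal tori correspond to the $W$-classes of homomorphisms $w:\Gamma\to W\rtimes\Delta$ over $\Delta$ for which $\hT^{w(\Gamma)}$ is finite \cite{Rag}, \cite[\S10]{Kot}. Under this correspondence $W_S$ is the centralizer of $w(\Gamma)$ in $W$, and $|H^1(F,S)|=|\hT^{w(\Gamma)}|$.

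For elliptic $S$, the map $H^1(F,S)\to H^1(F,G)$ is a surjection onto a group of order $|Z(\hG)^\Gamma|$ \cite[\S\S1, 10]{Kot}. Its kernel classifies the rational classes of embeddings of $S$ stably conjugate to the given one. So if $S_1,\dots,S_k\in\mathscr S$ are the tori stably conjugate to $S$, and $W_i=N_G(S_i)(F)/S_i(F)$, then
\begin{equation}\label{eq:rational}
 \sum_{i=1}^k\frac{\vol S_i(F)}{|W_i|}=m_S.
\end{equation}

For any maximal torus $S$ and $X\in\fr s^*\otimes\overline F$, put $X_\alpha=X(d\alpha^\vee(1))$ and
\[
 \|X\|=\max_\alpha|X_\alpha|,\qquad \nu(X)=\min_\alpha|X_\alpha|,\qquad
 P(X)=\prod_{\alpha\in R}\max(1,|X_\alpha|).
\]
The fixed space of an element $w\ne1$ of $W$ lies in a root hyperplane. Some linear form $X\mapsto X_\alpha$ therefore factors through $w-1$, and
\begin{equation}\label{eq:free}
 \nu(X)\ll\|wX-X\|\qquad(w\ne1).
\end{equation}

\begin{definition}\label{def:cell}
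Fix $c>0$, and one torus $S$ in each elliptic stable class. Put $\Lambda_S=\{X\in\fr s^*:\|X\|\le c\}$. A \emph{cell} is a set $U=W_S(X+\Lambda_S)$ with $X\in\fr s^*$ and $\nu(X)>c$. Its degree is
\[
 d(U)=|D(X)|^{1/2}/\vol S(F).
\]
\end{definition}

The next lemma is the formal degree formula for tori; compare \cite{GG,HII}.

\begin{lemma}\label{lem:torus}
For an anisotropic torus $S$ one has
$\vol S(F)=|H^1(F,S)|\,/\,|\gamma(0,X^*(S)\otimes\C,\psi)|$.
\end{lemma}
\begin{proof}
Let $S\to S'$ be an isogeny with kernel $M$ of order $n$. It pulls $\omega_{S'}$ back to $\pm n\omega_S$. Since $H^2(F,S)=0$, the cohomology sequence gives
\[
 \frac{\vol S'(F)}{|H^1(F,S')|}
 =\frac{\vol S(F)}{|H^1(F,S)|}\cdot
  \frac{|n|\cdot\#H^1(F,M)}{\#H^0(F,M)\cdot\#H^2(F,M)}.
\]
The last factor is $1$ by Tate's Euler characteristic formula. Thus the ratio of the two sides of the lemma is an isogeny invariant. It is also multiplicative and positive.

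By Artin's induction theorem it is enough to treat $S=(\operatorname{Res}_{L/F}\mathbb G_m)/\mathbb G_m$. Let $e$, $f$ and $\mathrm{disc}$ be the ramification index, residue degree and discriminant of $L/F$. Then $|H^1(F,S)|=ef$, while
\[
 \vol S(F)=e\,|\mathrm{disc}|^{1/2}\frac{1-q^{-f}}{1-q^{-1}},\qquad
 |\gamma|=f\,|\mathrm{disc}|^{-1/2}\frac{1-q^{-1}}{1-q^{-f}}.\qedhere
\]
\end{proof}

\subsection{Points near a root hyperplane}

\begin{lemma}\label{lem:wall}
Let $S$ be a maximal torus split by a finite extension $E/F$. Fix $c>0$, and let $T\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item Let $V\subset\fr s^*\otimes E$ be an $F$-subspace such that $V\otimes_FE\to\fr s^*\otimes E$ is injective. Then
$\vol\{X\in V:\nu(X)\le c,\ P(X)\le T\}\ll T^{\beta+\eps}$.
\item One has $\vol\{X\in\fr s^*:\nu(X)\le c,\ |D(X)|\le T\}\ll T^{\beta+\eps}$.
\end{enumerate}
\end{lemma}
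\begin{proof}
(i) Given $X$, choose roots $\alpha_1,\dots,\alpha_\ell$ in turn. Let $R_i$ be the set of roots in the span of the first $i$ of them, and choose $\alpha_i$ to minimize $|X_\alpha|$ outside $R_{i-1}$. Let $n_i\ge0$ be the least integer with $|X_{\alpha_i}|\le q^{n_i}$. Then $n_1\le\dots\le n_\ell$ and $n_1=O(1)$. Moreover
\[
 \sum_{i=1}^{\ell-1}(n_{i+1}-n_i)(|R|-|R_i|)
 \le\sum_{i=1}^\ell n_i\,|R_i\setminus R_{i-1}|\le\log_qT+O(1).
\]
By the definition of $\beta$,
\[
 \sum_in_i=\ell n_1+\sum_{i=1}^{\ell-1}(n_{i+1}-n_i)(\ell-i)\le\beta\log_qT+O(1).
\]
There are thus $O((1+\log T)^\ell)$ choices of the $\alpha_i$ and $n_i$. Fix one. Some $\dim V$ of the forms $X\mapsto X_{\alpha_i}$ are coordinates on $V\otimes E$. The conditions $|X_{\alpha_i}|\le q^{n_i}$ define a lattice in $V$. Taking the determinant of one of its bases in these coordinates shows that its volume is $O(q^{\sum n_i})=O(T^\beta)$.

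(ii) Consider the part where $q^{-j-1}c<\nu(X)\le q^{-j}c$, with $j\ge0$. Multiplication by $\varpi^{-j}$ carries it into the set where $\nu\le c$ and $P\ll q^{j\ell h}T$. By (i) its volume is $O(q^{-j\ell}(q^{j\ell h}T)^{\beta+\eps})$. We may assume $\beta+\eps<1/h$, and then the sum over $j$ converges.
\end{proof}

\section{Discrete parameters on a deep ramification subgroup}\label{sec:galois}

At small primes the image of wild inertia need not be toral, and its centralizer need not be a Levi subgroup. Passing to a deeper subgroup removes the first difficulty. The second does not affect a counting argument.

\subsection{The invariant of a parameter}

\begin{lemma}\label{lem:jordan}
There is a finite Galois extension $E/F$, splitting every maximal torus of $G$, such that each discrete parameter maps $W_E$ into a torus of $\hG$.
\end{lemma}
\begin{proof}
By Jordan's theorem the finite group $\phi(W_F)$ has an abelian subgroup $A\subset\hG$ of bounded index. The group $A$ normalizes a maximal torus \cite{BS}, so it meets that torus in a subgroup of index at most $|W|$. Thus $\phi$ becomes toral over an extension of bounded degree. A $p$-adic field has finitely many extensions of each degree, and we take a compositum.
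\end{proof}

Choose an integer $n$ so large that $\exp$ identifies $\fr p_E^n$ with $U_n=1+\fr p_E^n$, and that $r=\varphi_{E/F}(n)$ exceeds the upper breaks of $E/F$. Here $\varphi_{E/F}$ is the Herbrand function. Then $I_F^r=I_E^n$, and reciprocity maps this group onto $U_n$.

Suppose that $\phi(W_E)\subset\hT$, and regard $\omega=\phi|_{I_F^r}$ as a homomorphism $U_n\to\hT$. There is an element $X\in X_*(\hT)\otimes E$ such that
\[
 \lambda(\omega(\exp y))=\psi\bigl(\tr_{E/F}(\langle\lambda,X\rangle y)\bigr)
 \qquad(\lambda\in X^*(\hT),\ y\in\fr p_E^n).
\]
It is unique modulo a fixed lattice $\mathcal L$. We call it the \emph{invariant} of $\phi$. By Lemma~\ref{lem:jordan}, every discrete parameter has an invariant, well defined up to $W$ and $\mathcal L$. An admissible identification $\widehat S\simeq\hT$ identifies $X_*(\hT)\otimes E$ with $\fr s^*\otimes E$, and then $X_\alpha=\langle\alpha^\vee,X\rangle$.

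Put $C=Z_{\hG}(\omega)$, with Lie algebra $\fr c$. Suppose that $\alpha^\vee\circ\omega\ne1$, and let $\fr p_E^{d}$ be the different of $E/F$. The last unit subgroup on which $\alpha^\vee\circ\omega$ is nontrivial has index $k=-\operatorname{val}_E(X_\alpha)-d-1\ge n$. In this range $\varphi_{E/F}(k)+1=(k+d+1)/e(E/F)$. So the root line of $\alpha^\vee$ has a slope $r_\alpha$ satisfying $q^{r_\alpha+1}=|X_\alpha|$. The representation $\widehat{\fr g}/\fr c$ has no inertia invariants, and its Artin conductor is $\sum(r_\alpha+1)$. Hence every discrete $\phi$ extending $\omega$ satisfies
\begin{equation}\label{eq:gamma}
 |\gamma(0,\Ad\circ\phi,\psi)|=|\gamma(0,\fr c,\psi)|\prod_{\alpha^\vee\circ\omega\ne1}|X_\alpha|^{1/2}.
\end{equation}

\subsection{Finitely many families}

\begin{proposition}\label{prop:families}
The number of elements of $\Phi(G)$ with a given invariant $X$ is bounded, and each has degree $\asymp P(X)^{1/2}$. Modulo $\mathcal L$, the invariants of discrete parameters lie in finitely many cosets $X_j+V_j$, where $V_j$ is a subspace as in Lemma~\ref{lem:wall}\textup{(i)}.
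\end{proposition}
\begin{proof}
First fix $\omega$. For a discrete $\phi$ extending it, $\phi|_{I_E}$ factors through the finite group $\OO_E^\times/\ker\omega$. Hence $\phi|_{I_F\times\SL_2}$ lies in one of finitely many conjugacy classes. Once this restriction is fixed, the image of Frobenius lies in a fixed coset of its centralizer $H$. By discreteness its $H$-conjugacy class is open in that coset. So only finitely many elements of $\Phi(G)$ lie over $\omega$.

Now let $\omega$ vary. The group $C$ contains $\hT$ and is determined by its roots and its Weyl group, so there are finitely many possibilities for it. The group $W_F$ acts on $Z(C)$ through $\Ad\circ\phi$. Two extensions of $\omega$ differ by a function with values in $C$, so this action depends only on $\omega$. It factors through $\Gal(E/F)$ and the finite group $N_{{}^LG}(C)/C$. There are therefore finitely many possible actions. Fix $C$ and the action. Then $\omega$ belongs to
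\[
 \mathcal A=\Hom_{\Gal(E/F)}(U_n,Z(C)).
\]

Let $A$ be the $F$-torus dual to $\widehat A=Z(C)^\circ$, and let $V=(X_*(\widehat A)\otimes E)^{\Gal(E/F)}$ be the dual of its Lie algebra. The image of $V$ in $\mathcal A$ has finite index. Indeed $\Hom(U_n,\pi_0Z(C))$ is finite, and so is the first cohomology of $\Gal(E/F)$ with values in a lattice. Every element of this image is the restriction of a cocycle $\kappa:W_F\to\widehat A$. To see this, take $Y\in V$ and extend $\psi(Y(\log\cdot))$ from the norm of $X_*(A)\otimes U_n$ to a character of $A(F)$. Then apply the correspondence for tori, under which restriction to $W_E$ is composition with the norm \cite{YuTori}.

In each coset of the image of $V$ which contains one of our $\omega$, choose such an element $\omega_0$. Any other $\omega$ in that coset, with the same $C$ and the same action, is $\kappa\omega_0$ for a cocycle $\kappa$ as above. The map $\phi\mapsto\kappa^{-1}\phi$ is a bijection from the parameters extending $\omega$ to those extending $\omega_0$. Elements centralizing these parameters, or conjugating one to another, lie in $C$, where $\kappa$ is central. So the bijection preserves conjugacy, $S_\phi$, the relevant enhancements, and the representation on $\fr c$.

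There are finitely many $\omega_0$. The first paragraph now bounds the number of enhanced parameters over $\omega$. It also shows that $\dim\rho$, $|S_\phi|$ and $\gamma(0,\fr c,\psi)$ take finitely many values. The estimate for the degree follows from \eqref{eq:gamma}.
\end{proof}

\subsection{Regular parameters}

For large $c$, let $\Phi_{\mathrm{reg}}$ be the set of elements of $\Phi(G)$ whose invariant satisfies $\nu(X)>c$.

\begin{proposition}\label{prop:galois-cells}
For all sufficiently large $c$, the set $\Phi_{\mathrm{reg}}$ is a disjoint union of subsets $\Phi_U$ indexed by the cells. For a cell $U\subset\fr s^*$, the set $\Phi_U$ has $m_S\vol U$ elements. They are cuspidal of degree $d(U)$. They are torally wild if and only if $S$ is tame.
\end{proposition}
\begin{proof}
If $\nu(X)>c$, no root is trivial on $\omega$, and by \eqref{eq:free} no nontrivial element of $W$ fixes $\omega$. Hence $C=\hT$. So $\phi$ is trivial on $\SL_2$ and normalizes $\hT$. It lifts a homomorphism $w:\Gamma\to W\rtimes\Delta$, and $S_\phi=\hT^{w(\Gamma)}$. Thus $\phi$ is discrete exactly when $w$ belongs to an elliptic torus $S$.

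Fix $w$. It has a lift $\phi_0$ \cite[\S2.6]{LS}, with invariant $X_0$ say. Its lifts modulo $\hT$-conjugacy form a torsor under $H^1(W_F,\widehat S)$, the character group of $S(F)$. Let $\fr s_1$ be the trace of $X_*(S)\otimes\fr p_E^n$. Twisting $\phi_0$ by a character $\chi$ gives the invariant $X_0+Y$, where $Y\in\fr s^*/\fr s_1^\perp$ describes $\chi$ on $\exp\fr s_1$. Each $Y$ arises from
\[
 [S(F):\exp\fr s_1]=\vol S(F)\cdot\vol\fr s_1^\perp
\]
characters. Take $c$ larger than the norms of $X_0$ and of the elements of $\mathcal L$ and $\fr s_1^\perp$. Then $Y+\Lambda_S$ is the set of points of $\fr s^*$ within distance $c$ of the invariant. It therefore depends $W_S$-equivariantly on the lift.

The number of lifts with $Y\in U$ is $\vol S(F)\vol U$. Two of them are $\hG$-conjugate exactly when they lie in one $W_S$-orbit, and $W_S$ acts freely on them. The group $S_\phi^+$ lies in a torus, so each lift has $|H^1(F,S)|/|Z(\hG)^\Gamma|$ relevant enhancements, all of dimension one. This gives $m_S\vol U$ cuspidal enhanced parameters. Their degree is $d(U)$ by \eqref{eq:gamma} and Lemma~\ref{lem:torus}.

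If $\phi(P_F)$ lies in a maximal torus, that torus centralizes $\omega$ and so equals $\hT$. Hence $\phi$ is torally wild exactly when $w(P_F)=1$.
\end{proof}

\section{Discrete series on a small compact subgroup}\label{sec:spectrum}

We now prove the analogue of Proposition~\ref{prop:families} for representations. In this section we identify $\fr g^*$ with $\fr g$ by the Killing form, and use the norm defined by a lattice in $\fr g$. On each of the finitely many Cartan subspaces from $\mathscr S$ it is equivalent to the earlier norm, and $|\alpha(X)|\asymp|X_\alpha|$. We write $gY$ for $\Ad(g)Y$.

\subsection{The spectrum of a representation}

We use Howe's Kirillov theory in the form that is valid for all $p$ \cite{How77}, \cite[\S17]{HC}. There are arbitrarily small lattices $\fr k\subset\fr g$ with the following properties. The sets $K=\exp\fr k$ and $K'=\exp(\frac12\fr k)$ are pro-$p$ groups, and $K$ is normal in $K'$. The map $\exp$ is injective on $\Ad(G(F))\fr k$ and preserves measure on $\fr k$. Put $L=\fr k^\perp$ and $\psi_Y(\exp u)=\psi(Y(u))$. Then the $K'$-orbits $\Omega$ in $\fr g^*/L$ correspond bijectively to the $K'$-orbits $\mathbf d$ of irreducible representations of $K$, by the rule
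\begin{equation}\label{eq:kirillov}
 \sum_{\sigma\in\mathbf d}\dim\sigma\cdot\tr\sigma=\sum_{Y\in\Omega}\psi_Y.
\end{equation}
In particular $\dim\sigma\asymp|\Omega|^{1/2}$. We fix such a lattice, small enough that $[\fr k,\fr k]\subset p^2\fr k$ and that $K$ fixes a chamber of the building pointwise.

For an irreducible smooth representation $\pi$, let $\Sigma(\pi)\subset\fr g^*$ be the union of the cosets in those $\Omega$ which occur in $\pi|_K$. It is nonempty and $K$-stable.

\begin{lemma}\label{lem:move}
Let $\Theta_\pi$ be the distribution character of $\pi$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item For a lattice $\fr k_1\subset\fr k$, the number $\Theta_\pi(\overline{\psi_Y}\,1_{\exp\fr k_1})$ is nonzero if and only if $\Sigma(\pi)$ meets $Y+\fr k_1^\perp$.
\item If $Y\in\Sigma(\pi)$ and $g\in G(F)$, then $\Sigma(\pi)$ meets $gY+gL+L$.
\item If $Y\in\Sigma(\pi)$, then every orbit $\Omega'$ occurring in $\pi$ meets $g(Y+L)$ for some $g\in G(F)$.
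\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:kirillov}, the restriction of $\Theta_\pi$ to $K$ is a sum of the $\psi_{Y'}$ over $Y'\in\Sigma(\pi)/L$, with positive coefficients. This gives (i). For (ii), apply (i) to $\fr k\cap g^{-1}\fr k$ and use the invariance of $\Theta_\pi$.

For (iii), let $\Omega$ be the orbit of $Y$. Since $\pi$ is irreducible, any two of its $K$-types are intertwined by some $g$. The functions \eqref{eq:kirillov} for $\Omega'$ and $g\Omega$ then have positive inner product on $K\cap gKg^{-1}$. Hence $\Omega'$ meets $g\Omega$.
\end{proof}

\subsection{Reduction to a Cartan subspace}

Let $M$ be the connected centralizer of a semisimple element of $\fr g$. Write $\fr m=\fr z\oplus\fr m'$ for the sum of the center and the derived algebra. For $Z\in\fr z$, let $\nu_M(Z)$ be the minimum of $|\alpha(Z)|$ over the roots outside $M$. Put $\nu_G=\infty$.

\begin{lemma}\label{lem:transverse}
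There is a constant $C_M$ with the following property. Let $Z\in\fr z$, $Y\in\fr m'$ and $e\in\fr g$ satisfy $\nu_M(Z)\ge C_M\max(1,\|Y\|,\|e\|)$. Then $Z+Y+e$ is $K$-conjugate to $Z+Y+e'$, with $e'\in\fr m$ and $\|e'\|\le C_M\|e\|$.
\end{lemma}
\begin{proof}
Use a norm adapted to $\fr g=\fr m\oplus\fr m^\perp$, and write $e=e_0+e_1$ accordingly. The map $\ad(Z+Y)$ is invertible on $\fr m^\perp$, with inverse of norm $O(1/\nu_M(Z))$. Choose $u\in\fr m^\perp$ with $[u,Z+Y]=-e_1$. If $C_M$ is large, then $u\in\fr k$ and
\[
 \exp(u)(Z+Y+e)=Z+Y+e_0+O\bigl(\|e_1\|\,\|e\|/\nu_M(Z)\bigr).
\]
The new error has norm at most $\|e\|$, and its component in $\fr m^\perp$ has norm at most $\|e_1\|/q$. Iterate and pass to the limit.
\end{proof}

\begin{proposition}\label{prop:cartan}
There is a constant $C_0$ such that, for every irreducible $\pi$, some point of $\Sigma(\pi)$ is within distance $C_0$ of $\fr s^*$ for some $S\in\mathscr S$.
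\end{proposition}
\begin{proof}
Suppose not. Take spectra $\Sigma_i=\Sigma(\pi_i)$ whose distances from these subspaces tend to infinity. By Lemma~\ref{lem:move}(ii), the distance of $\Sigma_i$ from any fixed Cartan subspace then tends to infinity. We pass to subsequences freely.

Say that $M$ is \emph{attained} if, along a subsequence, there are points $Z_i+Y_i\in\Sigma_i$ with
\[
 Z_i\in\fr z,\qquad Y_i\in\fr m',\qquad \nu_M(Z_i)/\max(1,\|Y_i\|)\to\infty.
\]
The group $G$ is attained. Choose an attained $M$ of least dimension. Since $\fr z$ lies in a Cartan subspace, the numbers $r_i=\|Y_i\|$ tend to infinity.

Among the points $Z+Y$ of $\Sigma_i\cap\fr m$ with $\|Z-Z_i\|\le r_i$, choose one for which $\|Y\|$ is least, and rename it $Z_i+Y_i$. We keep the original $r_i$. The ball of radius $r_i$ about $Z_i$ is unchanged, the displayed condition still holds, and again $\|Y_i\|\to\infty$. Choose scalars $t_i$ such that $Y_i/t_i\to y\ne0$. By Lemmas~\ref{lem:move}(ii) and~\ref{lem:transverse}, for each fixed $m\in M(F)$ and all large $i$,
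\begin{equation}\label{eq:step}
 \Sigma_i\cap\fr m\ \text{ contains a point }\ Z_i+mY_i+O_m(1).
\end{equation}

If $y$ is nilpotent, choose $m$ with $\|my\|<\|y\|$. Then \eqref{eq:step} contradicts the minimality of $\|Y_i\|$.

So the semisimple part $s\in\fr m'$ of $y$ is nonzero. It lies in the closure of the $M(F)$-orbit of $y$. By \eqref{eq:step} and a diagonal argument, $\Sigma_i$ contains a point $Z_i+t_is+o(|t_i|)$. Let $M_1\subsetneq M$ be the connected centralizer of $s$ in $M$. The element $Z_i+t_is$ is central in $\fr m_1$, and $\nu_{M_1}(Z_i+t_is)\asymp|t_i|$. Lemma~\ref{lem:transverse} for $M_1$ moves our point into $\fr m_1$, with an error that is still $o(|t_i|)$. Thus $M_1$ is attained, a contradiction.
\end{proof}

\subsection{Formal degrees and multiplicities}

\begin{lemma}\label{lem:divisible}
For $\pi\in\Pi(G)$, let $\delta(\pi)$ be the least dimension of an irreducible constituent of $\pi|_K$. Then $d(\pi)\gg\delta(\pi)$.
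\end{lemma}
\begin{proof}
The Euler--Poincar\'e function of $\pi$ is a pseudo-coefficient, so its value at $1$ is $d(\pi)$ \cite[\S III.4]{SS}. Explicitly,
\[
 d(\pi)=\sum_\tau(-1)^{\dim\tau}\frac{\dim\pi^{U_\tau}}{\vol G_\tau}.
\]
Here $\tau$ runs over representatives for the orbits of facets, which we take in the closed chamber fixed by $K$. The group $G_\tau$ is the stabilizer of $\tau$, and $U_\tau$ is an open normal subgroup of $G_\tau$ depending on $\pi$.

Each $\pi^{U_\tau}$ is $K$-stable. The dimensions of its irreducible constituents are powers of $p$, so they are divisible by $\delta(\pi)$. Therefore $d(\pi)\vol K\prod_\tau[G_\tau:K]$ is a positive integer divisible by $\delta(\pi)$.
\end{proof}

\begin{proposition}\label{prop:bounded}
Let $S\in\mathscr S$ and $X\in\fr s^*$. The number of $\pi\in\Pi(G)$ for which $\Sigma(\pi)$ has a point within distance $C_0$ of $X$ is bounded. Each of them satisfies $d(\pi)\gg P(X)^{1/2}$.
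\end{proposition}
\begin{proof}
For $u\in\fr k$, the operator $(e^{\ad u}-1)/\ad u$ is an automorphism of $L$. So $\exp u$ fixes a coset $Y+L$ exactly when $[u,Y]\in L$. By the theory of elementary divisors, the orbit $\Omega_Y$ of this coset satisfies
\begin{equation}\label{eq:orbit}
 |\Omega_Y|\asymp\max_{i\ge0}\|{\wedge^i}\ad Y\|.
\end{equation}

Suppose that $Y-X$ is bounded. In a fixed eigenbasis for $\fr s$, the matrix of $\ad Y$ is the diagonal matrix $\ad X$ plus a matrix with entries bounded by some $b\ge1$. Hence $|\Omega_Y|\ll P(X)$. Let $i$ be the number of eigenvalues of $\ad X$ of absolute value greater than $b$. The corresponding principal minor of $\ad Y$ has the same absolute value as their product, and every other principal minor of size $i$ is smaller. Thus $|\tr{\wedge^i}\ad Y|\gg P(X)$. This trace is invariant under conjugation, so \eqref{eq:orbit} gives $|\Omega_{gY}|\gg P(X)$ for all $g\in G(F)$.

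Now suppose that $Y\in\Sigma(\pi)$ and $\|Y-X\|\le C_0$. Apply the last estimate to the points of $Y+L$. By Lemma~\ref{lem:move}(iii), every $K$-type of $\pi$ has dimension $\gg P(X)^{1/2}$. Lemma~\ref{lem:divisible} gives $d(\pi)\gg P(X)^{1/2}$.

Let $e$ be the idempotent of the Hecke algebra which projects onto the $K$-types belonging to $\Omega_Y$. Bessel's inequality gives
\[
 \sum_{\pi\in\Pi(G)}d(\pi)\tr\pi(e)\le e(1)=|\Omega_Y|/\vol K\ll P(X).
\]
Each nonzero term is $\gg P(X)$, so the number of such terms is bounded. Finally, only boundedly many cosets $Y+L$ meet the ball of radius $C_0$ about $X$.
\end{proof}

\section{Representations attached to deep regular elements}\label{sec:regular}

It remains to find the discrete series lying over an element $X$ with $\nu(X)$ large. In that range the Campbell--Hausdorff formula reduces the problem to a Heisenberg group. The losses caused by wild ramification, and by the factor $\frac12$, are bounded independently of $X$.

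\subsection{The Heisenberg group}

Fix $S\in\mathscr S$. Write $\fr g=\fr s\oplus\fr v$, where $\fr v\otimes E$ is the sum of the root lines. Choose norms on these lines which are compatible with $\Gamma$. If $S$ is elliptic, make them compatible with the compact group $N_G(S)(F)$ as well, and put $z=1$. Otherwise choose a nontrivial $F$-cocharacter $\lambda$ of $S$, and put $z=\lambda(\varpi)$.

Let $X\in\fr s^*$ be regular, extended by zero on $\fr v$. Then $\langle u,u'\rangle=X([u,u'])$ is a symplectic form on $\fr v$. Its Heisenberg group is $\fr v\times\C^\times$, with product
\[
 (u,a)(u',a')=\bigl(u+u',\,aa'\psi(\tfrac12\langle u,u'\rangle)\bigr).
\]
For $t>0$ put
\[
 \fr j(t)=\{u\in\fr v:\|u_\alpha\|\le t\,|X_\alpha|^{-1/2}\text{ for all }\alpha\}.
\]
This is the set of $F$-points of a Galois-stable $\OO_E$-lattice. Its $\OO_E$-span contains the product of that lattice with the different of $E/F$. Hence the dual of $\fr j(t)$ for $\psi(\langle\,,\rangle)$ lies between $\fr j(C^{-1}/t)$ and $\fr j(C/t)$, with $C$ independent of $X$.

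We can therefore choose constants $t_1,t_2,t_3$ in turn, independent of $X$, such that the lattices $\fr a=\fr j(t_1)$, $\fr j=\fr j(t_2)$, $\fr n=\fr j(t_3)$ and the dual $\fr b$ of $\fr a$ satisfy
\[
 \tfrac12\langle\fr a,\fr a\rangle\subset\OO,\qquad
 \fr b+z\fr b\subset\fr j,\qquad
 \tfrac12\langle\fr j,\fr n\rangle\subset\OO,\qquad
 \fr n\subset\fr a\cap z\fr a.
\]

\begin{lemma}\label{lem:heisenberg}
There is a $W_S$-stable lattice $\fr s_0\subset\fr s$ such that the following hold whenever $\nu(X)$ is sufficiently large. For a lattice $\fr c$ between $\fr n$ and $\fr j$, put $J(\fr c)=\exp(\fr s_0\oplus\fr c)$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item The set $J(\fr j)$ is a subgroup of $K$, and
\[
 \kappa:J(\fr j)\longrightarrow(\fr j\times\C^\times)/(\fr n\times1),\qquad
 \exp(s+u)\longmapsto\bigl(u,\psi(X(s))\bigr)
\]
is a homomorphism. In particular each $J(\fr c)$ is a group, and $\psi_X$ is a character of $J(\fr a)$.
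\item Let $\fr s_0^\perp\subset\fr s^*$ be the dual lattice. Every element of $X+(\fr s_0\oplus\fr a)^\perp$ is $J(\fr b)$-conjugate to an element of $X+\fr s_0^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\fr l=\fr s_0\oplus\fr j$. For any prescribed $N$ we can arrange that $\fr l\subset\fr k$ and $[\fr l,\fr l]\subset p^N\fr l$. First choose $\fr s_0$ so small that $[\fr s_0,\fr j]\subset p^N\fr j$. Next, $|X_{\alpha+\alpha'}|\ll\max(|X_\alpha|,|X_{\alpha'}|)$. So the $\fr v$-component of $[\fr j,\fr j]$ lies in $\fr j(O(\nu(X)^{-1/2}))$, and its $\fr s$-component has norm $O(\nu(X)^{-1})$. It remains to take $\nu(X)$ large.

For $x,y\in\fr l$ and large $N$, the Campbell--Hausdorff formula has the form
\[
 \log(\exp x\exp y)=x+y+\tfrac12[x,y]+[x,x']+[y,y'],\qquad x',y'\in p^{N-O(1)}\fr l.
\]
The functional $X$ kills $[\fr s,\fr g]$. Thus $X([\fr l,\fr l])=\langle\fr j,\fr j\rangle$, which is bounded independently of $X$ and $\fr s_0$. For large $N$, the last two terms are therefore killed by $\psi\circ X$, and the $\fr v$-components of all the commutator terms lie in $\fr n$. This proves (i).

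For (ii), put $\fr l_1=\fr s_0\oplus\fr a$. The map $(u,Z)\mapsto\ad^*(u)X+Z$ is an isomorphism from $\fr b\times\fr s_0^\perp$ to $\fr l_1^\perp$. For large $N$ we have $[\fr b,\fr l_1]\subset p^2\fr l_1$. Hence $(u,Z)\mapsto\exp(u)(X+Z)-X$ differs from this isomorphism by a convergent power series with coefficients in $p\fr l_1^\perp$. By Hensel's lemma it maps onto $\fr l_1^\perp$.
\end{proof}

The commutator pairing on $J(\fr b)/J(\fr a)=\fr b/\fr a$ is nondegenerate. So $J(\fr b)$ has a unique irreducible representation $\eta$ containing the character $\psi_X$ of $J(\fr a)$, and $\dim\eta=[\fr b:\fr a]^{1/2}$. Through $\kappa$, it is realized on the vectors fixed by $\fr a\times1$ in the Schr\"odinger representation of $\fr v\times\C^\times$. Let $\Pi(S,X)$ be the set of irreducible representations of $G(F)$ which contain $(J(\fr a),\psi_X)$. It depends only on $X+\fr s_0^\perp$.

\subsection{Elliptic tori}

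\begin{proposition}\label{prop:elliptic}
Let $S,S'\in\mathscr S$ be elliptic, and let $\nu(X)$ and $\nu(X')$ be sufficiently large. The set $\Pi(S,X)$ consists of $[S(F):\exp\fr s_0]$ compactly induced supercuspidal representations, each of degree $|D(X)|^{1/2}/\vol S(F)$. It equals $\Pi(S',X')$ if $S=S'$ and the cosets $X+\fr s_0^\perp$ and $X'+\fr s_0^\perp$ are $N_G(S)(F)$-conjugate. Otherwise the two sets are disjoint.
\end{proposition}
\begin{proof}
Use primes for the objects attached to $X'$. If $g$ intertwines $\psi_X$ with $\psi_{X'}$, then it carries a point of $X+(\fr s_0\oplus\fr a)^\perp$ into $X'+(\fr s_0'\oplus\fr a')^\perp$. By Lemma~\ref{lem:heisenberg}(ii), some $g_1\in J'(\fr b')\,g\,J(\fr b)$ carries a point of $X+\fr s_0^\perp$ into $X'+\fr s_0'^\perp$. These points are regular, so $S=S'$ and $g_1\in N_G(S)(F)$. This proves disjointness. Equality in the conjugate case follows from the choice of norms.

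If $X=X'$, then \eqref{eq:free} forces $g_1\in S(F)$. The intertwining of $\psi_X$ is therefore the compact open group $\widetilde J=S(F)J(\fr b)$, which normalizes $\psi_X$. By Mackey theory, compact induction is a bijection from the irreducible representations of $\widetilde J$ containing $\eta$ to $\Pi(S,X)$, and the induced representations are supercuspidal.

The group $S(F)$ acts on $\fr v$ symplectically and preserves $\fr a$. Its Weil operators preserve the space of $\eta$ and implement conjugation on $J(\fr b)$. These operators commute with one another, since commuting elements of a symplectic group have commuting lifts to the metaplectic group \cite[Ch.~2, II.5]{MVW}. The obstruction to extending $\eta$ is thus a symmetric $2$-cocycle of the finite abelian group $\widetilde J/J(\fr b)=S(F)/\exp\fr s_0$, with values in $\C^\times$. Such a cocycle is a coboundary. So the irreducible representations of $\widetilde J$ containing $\eta$ are its $[S(F):\exp\fr s_0]$ extensions.

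The degree of each induced representation is
\[
 \frac{\dim\eta}{\vol\widetilde J}=\frac{[\fr b:\fr a]^{1/2}}{\vol S(F)\,\vol\fr b},
\]
where $\fr v$ has the quotient measure. In the coordinates of a Chevalley basis the symplectic form is $\sum_{\alpha>0}X_\alpha\,du_\alpha\wedge du_{-\alpha}$. Its self-dual measure is therefore $|D(X)|^{1/2}$ times the quotient measure. The self-dual volume of $\fr b$ is $[\fr b:\fr a]^{1/2}$, and the formula follows.
\end{proof}

\subsection{Tori which are not elliptic}

\begin{proposition}\label{prop:split}
If $S$ is not elliptic and $\nu(X)$ is sufficiently large, then $\Pi(S,X)$ contains no discrete series representation.
\end{proposition}
\begin{proof}
Decompose $\fr v=\fr v_-\oplus\fr v_0\oplus\fr v_+$ by the sign of the weights of $\lambda$. The lattices $\fr a$ and $\fr b$ decompose accordingly, and $\fr b_+$ is dual to $\fr a_-$. Put $\fr c=\fr a_-\oplus\fr a_0\oplus\fr b_+$ and $H=J(\fr c)$. This group has the Iwahori decomposition
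\[
 H=\exp(\fr a_-)\exp(\fr s_0\oplus\fr a_0)\exp(\fr b_+).
\]
The subgroups $\fr a_-\times1$, $\fr a_0\times1$ and $\fr b_+\times1$ of the Heisenberg group commute. So $H$ has a character $\xi$ which equals $\psi_X$ on the middle factor and is trivial on the other two. It extends $\psi_X|_{J(\fr a)}$, and hence occurs in $\eta$.

Let $e$ be the idempotent of $\xi$, and put $\delta=[\fr b_+:z\fr b_+]=[z\fr a_-:\fr a_-]>1$. The Iwahori decomposition gives
\[
 ez^ke=(eze)^k,\qquad \vol(Hz^kH)=\delta^k\vol H\qquad(k\ge1).
\]
The idempotent $zez^{-1}$ is supported on $J(z\fr c)\subset J(\fr j)$. Take $g=\exp(s+u)\in J(z\fr c)$. By Lemma~\ref{lem:heisenberg}(i), $g$ normalizes $H$ and multiplies $\xi$ by the character $\psi(\pm\langle u,\cdot\rangle)$. Thus $ege=0$ unless $\langle u,\fr c\rangle\subset\OO$, which for $u\in z\fr c$ means $u\in\fr c$. The subgroup $J(\fr c\cap z\fr c)$ has index $\delta$ in $J(z\fr c)$, and $\xi$ agrees with its $z$-conjugate there. It follows that $e(zez^{-1})e=\delta^{-1}e$.

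Let $\pi\in\Pi(S,X)$ be unitary. The last identity shows that $\delta^{1/2}\pi(eze)$ is a unitary operator on the nonzero finite-dimensional image of $\pi(e)$. For every $k\ge1$ we obtain
\[
 \int_{Hz^kH}\|\pi(e)\pi(g)\pi(e)\|_{\mathrm{HS}}^2\,dg=\vol H\cdot\tr\pi(e).
\]
These double cosets are distinct, so $\pi$ is not square-integrable.
\end{proof}

\section{Comparison of the two sides}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $c$ large enough for Proposition~\ref{prop:galois-cells} and for the results of Section~\ref{sec:regular}. Take it also large compared with $C_0$ and with the constants of Lemma~\ref{lem:transverse} for the tori in $\mathscr S$, and such that $\fr s_0^\perp\subset\Lambda_S$ for each elliptic $S$. Let $\Pi_{\mathrm{reg}}$ be the union of the sets $\Pi(S,X)$ with $S\in\mathscr S$ elliptic and $\nu(X)>c$.

(i) Let $U\subset\fr s^*$ be a cell. Transport it to the stably conjugate tori $S_i\in\mathscr S$, and let $\Pi_U$ be the union of the sets $\Pi(S_i,X)$ with $X\in U$. By \eqref{eq:free}, $W_i$ acts freely on the cosets of $\fr s_0^\perp$ in $U$. By Proposition~\ref{prop:elliptic}, each orbit contributes $\vol S_i(F)\cdot\vol\fr s_0^\perp$ representations. Using \eqref{eq:rational} and Proposition~\ref{prop:galois-cells}, we find
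\[
 |\Pi_U|=\sum_i\frac{\vol S_i(F)\,\vol U}{|W_i|}=m_S\vol U=|\Phi_U|.
\]
All members of $\Pi_U$ and $\Phi_U$ have degree $d(U)$, and the sets $\Pi_U$ partition $\Pi_{\mathrm{reg}}$. Choose a bijection $\Pi_U\to\Phi_U$ for each cell.

(ii) Consider an element of $\Phi(G)\setminus\Phi_{\mathrm{reg}}$ of degree at most $B$. By Proposition~\ref{prop:families}, its invariant is $X_j+Y$ with $Y\in V_j$, $\nu(Y)=O(1)$ and $P(Y)\ll B^2$. By Lemma~\ref{lem:wall}(i) there are $O(B^{2\beta+\eps})$ such invariants modulo $\mathcal L$. Each carries a bounded number of enhanced parameters.

Now let $\pi\in\Pi(G)$. By Proposition~\ref{prop:cartan}, $\Sigma(\pi)$ has a point within distance $C_0$ of some $X\in\fr s^*$, with $S\in\mathscr S$. Suppose that $\nu(X)>c$. Lemma~\ref{lem:transverse} gives a point $X'\in\Sigma(\pi)\cap\fr s^*$ at bounded distance from $X$, and $\nu(X')=\nu(X)$. Lemma~\ref{lem:move}(i) shows that $\pi\in\Pi(S,X')$. By Proposition~\ref{prop:split} the torus $S$ is elliptic, so $\pi\in\Pi_{\mathrm{reg}}$.

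Thus $\nu(X)\le c$ if $\pi\notin\Pi_{\mathrm{reg}}$. If also $d(\pi)\le B$, then $P(X)\ll B^2$ by Proposition~\ref{prop:bounded}. By Lemma~\ref{lem:wall}(i), the set of such $X$ is covered by $O(B^{2\beta+\eps})$ balls of radius $C_0$. Each ball accounts for a bounded number of $\pi$, again by Proposition~\ref{prop:bounded}.

(iii) The cells of $S$ of degree at most $B$ make up the part of the region in \eqref{eq:V} where $\nu(X)>c$. This part is bounded. By Lemma~\ref{lem:wall}(ii) the remaining part has volume $O(B^{2\beta+\eps})$. So $V_S(B)$ is finite, and these cells contribute $V_S(B)+O(B^{2\beta+\eps})$ objects on each side. Together with (i) and (ii) this gives the four asymptotic formulas.

Since $D$ is homogeneous of degree $\ell h$,
\begin{equation}\label{eq:scale}
 V_S(q^{\ell h/2}B)=q^\ell V_S(B).
\end{equation}
Each $V_S$ is positive and nondecreasing, and $G$ has an elliptic maximal torus. Hence $V(B)\asymp B^{2/h}$.
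\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
By Theorem~\ref{thm:main}(ii), the parameters outside $\Phi_{\mathrm{reg}}$ have finite total weight. By \eqref{eq:scale} and partial summation, the parameters of degree at most $B$ in the cells of $S$ have total weight $r_S\log B+O(1)$, with $r_S>0$. By Proposition~\ref{prop:galois-cells}, the limit is
\[
 \sum_{S\ \mathrm{tame}}r_S\Big/\sum_Sr_S.
\]

Let $G=\SL_2$, so that $2/h=1$. The elliptic stable classes correspond to the quadratic extensions $L/F$, with $S(F)\simeq L^\times/F^\times$ and $|H^1(F,S)|=|W_S|=2$. There are thus as many enhanced parameters of a given large conductor as there are characters $\chi$ of $L^\times/F^\times$. The adjoint representation is the sum of the quadratic character of $L/F$ and the representation induced from $\chi$.

If $L/F$ is unramified, there are $(q^2-1)q^{k-2}$ characters of conductor $k\ge2$. The degree is $q^{k+1}/(q+1)$, so each $k$ contributes the weight $(q-1)(q+1)^2q^{-3}$.

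If $L/F$ is ramified with discriminant exponent $a$, the conductors are even, and there are $2(q-1)q^{k-1}$ characters of conductor $2k$. The degree is $q^{a+k}/2$, so each $k$ contributes $4(q-1)q^{-1-a}$. Serre's mass formula \cite{Ser} gives $\sum_Lq^{-a}=2/q$. The ramified extensions together contribute $8(q-1)q^{-2}$ for each $k$.

In both cases, raising $k$ by one multiplies the degree by $q$. For $p=2$ only the unramified torus is tame, and the stated ratio follows.
\end{proof}

\end{document}
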